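\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newenvironment{st}[1]{\par\medskip\noindent{\bf #1.}\ \slshape}{\par\medskip}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fd}{\mathfrak d}
\newcommand{\tG}{\tilde G}
\newcommand{\tpi}{\tilde\pi}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Classification and base change for unitary groups over local fields of any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

For $p$-adic fields the results of this article are known. M{\oe}glin \cite{M} classified the discrete series of unitary groups by their base change. Mok \cite{Mok}, following Arthur, and Kaletha--M\'{\i}nguez--Shin--White \cite{KMSW} then proved the character identities with the signs left conjectural in \cite{M}. We remove the hypothesis on the field: the whole classification, including the existence of transfer and the character identities, holds over ${\mathbb F}_q((t))$ for every $q$ and in every rank. Characteristic $2$ and wildly ramified unitary groups are allowed.

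The $p$-adic theorem is our input. By \cite{AGIKMS} its last hypothesis was the twisted weighted fundamental lemma, which is supplied by the recent preprint \cite{HD}. Nothing is assumed in characteristic $p$. In particular we do not use the local integrability of characters there; see \cite{AGKS} and \cite{AAGKS} for work on that problem.

Here are the results. Let $E/F$ be a separable quadratic extension of non-archimedean local fields, and let $V^+,V^-$ be the two hermitian spaces of dimension $n$. We show that the tempered representations of $U(V^+)$ and $U(V^-)$ are in bijection with the pairs $(\ph,\ep)$. Here $\ph$ is a bounded $n$-dimensional representation of $W_E\times SL(2,{\mathbb C})$, conjugate self-dual of sign $(-1)^{n-1}$, and $\ep$ is a character of the component group of its centralizer. Every test function, on a unitary group or on twisted $GL(n,E)$, has a transfer to every elliptic endoscopic group, and the bijection is characterized by the twisted and ordinary character identities. The precise statement is in \ref{main}.

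It follows that a $\theta$-discrete representation of $GL(n,E)$ comes from exactly one endoscopic datum, that a packet of discrete series has $2^{\ell(\ph)-1}$ elements, and that cuspidal representations correspond to parameters without gaps and alternating characters. For the quasi-split group we also show that the semisimplification of $\ph$ is the parameter of Genestier--Lafforgue, and we construct the Arthur packets.

The closest earlier work in characteristic $p$ is that of Ganapathy--Varma \cite{GV}. They obtain the Langlands correspondence for split classical groups, under restrictions on $p$, by combining depth bounds in characteristic zero with the close fields of Deligne \cite{De} and Kazhdan \cite{K2}. We follow the same plan. For unitary groups one had semisimple parameters \cite{GeL}, parameters for cuspidal representations \cite{GaL}, and base change for generic representations \cite{Lo}; for Yu's cuspidal representations see \cite{CF}. Transfer was known for large $p$ \cite{GH}, and the fundamental lemma for all $p$ by Bartling--Ito \cite{BI}. Section~2 adapts known arguments. The comparison of Hecke algebras is due to Kazhdan and Ganapathy \cite{K2}, \cite{G2}, that of Whittaker models to Lemaire and Ganapathy \cite{L2}, \cite{G1}, and that of orbital integrals, in other settings, to Lemaire and Bartling--Ito \cite{L1}, \cite{BI}. Our henselian ring is a variant of that of Li-Huerta \cite{LH}. Badulescu \cite{Ba} already transported harmonic analysis on $GL(n)$ in this way.

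Two things stand in the way of the plan when $p$ is small. Let $F_i$ be $p$-adic fields tending to $F$. One must bound the level of a representation in terms of that of its parameter, and conversely, uniformly in $i$. One must also know that, over $F$, regular orbital integrals determine traces. We get both from one estimate (\ref{tight}): the elliptic classes of small discriminant carry little of the $L^2$ norm of an orbital integral, uniformly in $i$. Its proof counts in the Cartan decomposition and never enumerates the maximal tori, whose number of classes need not stay bounded.

We do not treat symplectic or orthogonal groups, nor Arthur packets for the group that is not quasi-split.

\section{Definitions}

\subsection{The groups and their stable conjugacy classes}\label{groups}

Let $\varpi,\varpi_E$ be uniformizers of $F,E$, let $q$ be the residual cardinality of $F$, and write $\cO_E=\cO_F[\alpha]$. Let $\omega$ be the quadratic character of $F^*$ attached to $E$. Put $\theta(g)=\Phi\,{}^t\bar g^{-1}\Phi^{-1}$, where $\Phi$ is antidiagonal with alternating entries $\pm1$, and $\tG_n=GL(n,E)\theta$. We label the hermitian spaces so that $U(n):=U(V^+)$ is quasi-split and so that adding a hyperbolic plane preserves the sign.

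A hermitian space $(V,h)$, with anisotropic kernel $V_{an}$, is given the following basis: first $e_1,\dots,e_d$, then a basis of the lattice $\{v\in V_{an}:h(v,v)\in\cO_F\}$, then $e_{-d},\dots,e_{-1}$. The $e_j,e_{-j}$ are hyperbolic pairs with $h(e_j,e_{-j})=(\alpha-\bar\alpha)^{-1}$. This basis spans a maximal lattice.

We consider three kinds of spaces $X$, each with a group $G$ acting by conjugation:
$$X=G=U(V);\qquad X=\tG_n,\ G=GL(n,E);\qquad X=G=GL(n,E).$$
We call them the unitary, twisted and linear cases. The last is needed only for Levi subgroups.

Put $K=G\cap GL(n,\cO_E)$ and $K_r=G\cap(1+\varpi^rM_n(\cO_E))$ for $r\ge1$, and take $\vol K_1=1$. Let $M_0N_0$ be the upper minimal parabolic subgroup. If $G=GL(n,E)$, let $\Lambda={\mathbb Z}^n$ and $a_\lambda={\rm diag}(\varpi_E^{\lambda_j})$. If $G=U(V)$, let $\Lambda$ be the set of $(\lambda_1,\dots,\lambda_d,0,\dots,0,-\lambda_d,\dots,-\lambda_1)$ and use $\bar\varpi_E$ in the last $d$ places. Dominant means non-increasing. Let $\delta_\lambda$ be the modulus of $a_\lambda$ on $N_0$. The group $K$ is a special maximal compact subgroup \cite{BT}, so
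$$G=\bigcup_{\lambda}N_0a_\lambda K=\bigcup_{\lambda\ {\rm dominant}}Ka_\lambda K .$$
The normal subgroup $K_r$ inherits Iwahori factorizations from $GL(n,E)$. Hence $\vol(K_ra_\lambda K_r)=\delta_\lambda^{-1}\vol K_r$ for dominant $\lambda$.

A representation has \emph{level $\le r$} if it is generated by its $K_r$-fixed vectors. We use the following facts from \cite[\S3]{BD}. These representations form a finite product of Bernstein components, equivalent to the category of modules over $\cH(G,K_r)$. An irreducible representation has level $\le r$ if and only if its cuspidal support does. The algebra $\cH(G,K_r)$ is finite over its finitely generated centre, so it is noetherian and finitely presented. We also use that there are finitely many discrete series of level $\le r$, up to unramified twist \cite{W1}.

Let $e_r$ be the idempotent of $K_r$. The projection of $f\in C_c^\infty(X)$ to the components of level $\le r$ can be written $\sum u_j*e_r*v_j$, with $u_j$ on $X$ and $v_j$ on $G$. We call
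$$\sum e_r*v_j*u_j*e_r\eqno(1)$$
a \emph{truncation} of $f$ at level $r$. It is bi-invariant under $K_r$, has the same trace as $f$ on irreducible representations of level $\le r$, and has trace zero on the others.

For $x\in X$ put $y=x^2$ in the twisted case and $y=x$ otherwise. Let $P_x\in E[t]$ be the characteristic polynomial of $y$. A monic polynomial $P$ is \emph{regular} if
$$\fd(P):=\disc(P)P(1)P(-1)\neq0,$$
and $x$ is regular if $P_x$ is. Excluding the roots $\pm1$ is harmless, since orbital integrals are locally constant wherever $\disc P_x\ne0$. Let $P^*$ be the monic multiple of $t^{\deg P}\bar P(1/t)$. Let $\cC$ be the set of regular $P$ of degree $n$ with $P(0)\ne0$ and, except in the linear case, $P=P^*$.

Let $x$ be regular and $A=E[y]$. In the linear case its centralizer $T_x$ is $A^*$, and $x$ is \emph{elliptic} if $P_x$ is irreducible. In the other cases $A$ has an involution $t\mapsto t^*$ extending conjugation, with $y^*=y^{-1}$; in the twisted case $t^*=xt^{-1}x^{-1}$. Then $T_x=\{t:tt^*=1\}$, and $x$ is elliptic if every irreducible factor of $P_x$ is fixed by $*$, that is, if $T_x$ is compact.

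A cyclic vector identifies $E^n$ with $A$. The form $h$, or for $x=g\theta$ the sesquilinear form with matrix $(g\Phi)^{-1}$, becomes $\tr_{A/E}(c\,a^*b)$ for an invertible $c\in A$. The class of $x$ is given by $P_x$ and by $c$ modulo the norms $tt^*$. So if $P\in\cC$ has $k$ irreducible factors fixed by $*$, the classes above $P$ are indexed by $\{\pm1\}^k$, both in $\tG_n$ and in $U(V^+)\sqcup U(V^-)$. In the second case the product of the signs decides between the two groups. The regular classes of $X$ form a finite covering of an open and closed subset of $\cC$.

Give the maximal compact subgroup $T_x^c$ of $T_x$ volume $1$. Let $D$ be the Weyl discriminant; outside the linear case $|D(x)|=|\disc P_x|$. Put
$$J(x,f)=|D(x)|^{1/2}\int_{T_x\backslash G}f(g^{-1}xg)\,dg,\qquad J^{st}(P,f)=\sum_{P_x=P}J(x,f),$$
the sum being over classes. Let $dP$ be the measure on $\cC$ that is locally the image of the Haar measure of $T_x$ under the characteristic polynomial. It is the same in the unitary and twisted cases, and the Weyl formula reads
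$$\int_Xf=\int_{\cC}|D|^{1/2}J^{st}(P,f)\,dP.\eqno(2)$$
We match the measures on twisted and untwisted centralizers by identifying both with $\{tt^*=1\}$. With this convention no power of $|2|$ occurs in (2) or in the transfer. This matters when $p=2$.

\subsection{Transfer}\label{transfer}

Fix an additive character $\psi_F$ and pinnings of the groups $U(m)$, compatible with $U(m)\subset U(m+2)$. On $GL(n,E)$ take the standard pinning. These define generic characters $\chi$ of $N_0$.

Let $X$ be $U(V)$ or $\tG_n$. Its elliptic endoscopic groups are the $H=U(n_1)\times U(n_2)$ with $n_1+n_2=n$. For each we fix unitary characters $\mu_1,\mu_2$ of $E^*$. The restriction of $\mu_1$ to $F^*$ is $\omega^{n_2}$. That of $\mu_2$ is $\omega^{n_1}$ in the unitary case and $\omega^{n_1+1}$ in the twisted case. If $n_2=0$ we take $\mu_1=1$.

Suppose that $P_x=P_1P_2$ is regular, with $P_j=P_j^*$ of degree $n_j$. Let $A_2^0$ be the fixed algebra of $*$ in the factor of $A$ defined by $P_2$. Waldspurger \cite[1.10]{W2} has computed the transfer factors. With the Whittaker normalization they have the form
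$$\Delta(P_1,P_2,x)=\varepsilon(\tfrac12,\omega,\psi_F)^{m}\,
\mu_1\Bigl(\frac{P_1(0)}{P_1(-1)}\Bigr)\,\mu_2\Bigl(\frac{P_2(0)}{P_2(-1)}\Bigr)\,\omega\bigl(N_{A_2^0/F}(C_x)\bigr).\eqno(1)$$
Here $C_x$ is a Laurent monomial in $-1$, $c$, $y$, $1+y$, $P_x'(y)$, $P_x(-1)$ and a constant read off from the pinning. The exponent of $c$ is $\pm1$. The integer $m$ and all the exponents depend only on $n_1$, $n_2$ and the case; we shall not need their values. The formula makes sense in every characteristic, and in characteristic $p$ we take it as the definition of $\Delta$. For $n_2=0$ we have $\Delta=1$.

A function $f^H\in C_c^\infty(H)$ is a \emph{transfer} of $f\in C_c^\infty(X)$ if, whenever $P_1P_2$ is regular,
$$J^{st}((P_1,P_2),f^H)=\sum_{P_x=P_1P_2}\Delta(P_1,P_2,x)J(x,f).$$
A distribution is \emph{stable} if it kills every $f$ with $J^{st}(\cdot,f)=0$.

\subsection{Parameters and the main theorem}\label{main}

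For a representation $\sigma$ of $W_E\times SL(2,{\mathbb C})$, let $\sigma^*$ be its conjugate dual and $\pi(\sigma)$ the corresponding representation of a linear group (\cite{LRS} in characteristic $p$). The level of $\sigma$ is that of $\pi(\sigma)$. If $\sigma\simeq\sigma^*$, let $\tpi(\sigma)$ be the extension in which $\theta$ fixes the Whittaker functional of the standard module. We call $\pi(\sigma)$ \emph{$\theta$-discrete} if $\sigma$ is a sum of distinct irreducible conjugate self-dual representations.

A \emph{parameter} for $U(n)$ is an $n$-dimensional $\ph$, bounded on $W_E$ and conjugate self-dual of sign $(-1)^{n-1}$ in the sense of \cite[\S3]{GGP}. An irreducible representation is \emph{good} if it is conjugate self-dual of that sign. We call $\ph$ \emph{discrete} if it is a sum of distinct good representations. Let $A(\ph)$ be the elementary $2$-group with one basis element $z_\sigma$ for each good $\sigma\subset\ph$. For $\ph'\subset\ph$ put $z_{\ph'}=\prod z_\sigma^{m_\sigma}$, where $m_\sigma$ is the multiplicity of $\sigma$ in $\ph'$. A \emph{pair} $(\ph,\ep)$ is a parameter with a character of $A(\ph)$. Let $e(V)$ be the Kottwitz sign of $U(V)$.

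\begin{st}{Theorem}
Let $F$ be any non-archimedean local field.

(i) For all $X$ and $H$ as in \ref{transfer}, every $f\in C_c^\infty(X)$ has a transfer. For $X=\tG_n$ and $n_2=0$, every element of $C_c^\infty(U(n))$ is a transfer.

(ii) There is a unique family of bijections $(\ph,\ep)\mapsto\tau(\ph,\ep)$, from pairs onto the disjoint union of the tempered duals of $U(V^+)$ and $U(V^-)$, with the following properties. The group of $\tau(\ph,\ep)$ is $U(V^{\ep(z_\ph)})$. The distribution $S_\ph=\sum_{\ep(z_\ph)=1}\tr\tau(\ph,\ep)$ is stable. If $\ph_j$ is a parameter for $U(n_j)$, $\ph=\mu_1\ph_1\oplus\mu_2\ph_2$, and $f^H$ is a transfer of $f$, then
$$(S_{\ph_1}\otimes S_{\ph_2})(f^H)=
\begin{cases}\tr\tpi(\ph)(f)&\text{if }X=\tG_n,\\[2pt]
e(V^\pm)\displaystyle\sum_{\ep(z_\ph)=\pm1}\ep(z_{\mu_2\ph_2})\tr\tau(\ph,\ep)(f)&\text{if }X=U(V^\pm).\end{cases}\eqno(1)$$

(iii) The representation $\tau(\ph,\ep)$ is a discrete series if and only if $\ph$ is discrete. If $\ph=\sigma\oplus\ph_0\oplus\sigma^*$, the induced representation $\pi(\sigma)\rtimes\tau(\ph_0,\ep_0)$ is the sum of the $\tau(\ph,\ep)$ with $\ep$ extending $\ep_0$.

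(iv) A representation $\tau(\ph,\ep)$ of $U(n)$ is $\chi$-generic if and only if $\ep=1$.
\end{st}

As usual, the Langlands classification extends the bijection to all irreducible representations.

\subsection{Characteristic zero}\label{zero}

In characteristic zero the theorem is contained in \cite[2.5.1, 3.1.1, 3.2.1]{Mok}, \cite[1.6.1]{KMSW} and \cite{At}. We need four more facts about that case. The notation $S_\ph$ is extended to products of linear groups and groups $U(m)$; on a linear group it is the character of $\pi(\ph)$, and discrete means irreducible.

(a) On such a product, if $S_\ph(f)=0$ for all $\ph$, then $J^{st}(\cdot,f)=0$ (\cite[\S6]{Ar}, \cite[\S7]{Mok}). Applying this to constant terms, if $S_\ph(f)=0$ for all non-discrete $\ph$, then $J^{st}(\cdot,f)$ is supported on the elliptic set.

(b) A discrete series of $U(V)$, or a $\theta$-discrete representation extended to $\tG_n$, has a pseudo-coefficient. This is a function of trace $1$ on it and of trace $0$ on the other irreducible tempered representations of $G$, taken $\theta$-stable and extended in the twisted case (\cite{K1}, \cite{MW}).

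(c) One has $S_\ph(f)=\int_\cC s_\ph(P)J^{st}(P,f)\,dP$ for a function $s_\ph$. If $\ph$ is discrete for $U(n)$, the orthogonality relations give $\int_{ell}|s_\ph|^2dP\le2^n$. For $GL(n,E)$ they bound the integral over the elliptic $P$ with $|P(0)|$ fixed, in terms of $n$ only.

(d) Suppose that the representation $\tau(\ph,\ep)$ of $U(n)$ has cuspidal support $(\rho_1,\dots,\rho_k;\tau(\ph_0,\ep_0))$. Then the cuspidal support of $\pi(\ph)$ consists of the $\rho_j$, their conjugate duals, and that of $\pi(\ph_0)$. This is the extended cuspidal support of \cite[5.4, 5.5]{M}. In particular the level of the parameter is constant on each Bernstein component of $U(n)$.

\section{Close fields}

From now on $F={\mathbb F}_q((\varpi))$.

\subsection{Limits}\label{limits}

Choose $p$-adic fields $F_i$ with residue field ${\mathbb F}_q$, uniformizer $\varpi_i$ and ramification index at least $i$, so that $\cO_{F_i}/\varpi_i^i\simeq\cO_F/\varpi^i$. Fix a non-principal ultrafilter on the indices. ``Almost all $i$'' and ``bounded'' are always meant along this ultrafilter. Thus a sequence in a finite set is constant for almost all $i$.

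A bounded sequence $u_i\in F_i$ has a limit in $F$. Let $R$ be the ring of bounded sequences modulo equality for almost all $i$. It is local, the limit identifies its residue field with $F$, and it is henselian by Newton's method in the $F_i$. Hence points of smooth $R$-schemes lift from $F$ to $R$.

Lift the minimal polynomial of $\alpha$ to get $E_i/F_i$. These define an \'etale quadratic extension of $R$. Lift $\varpi_E$, the Gram matrices and the pinnings. The condition on the basis of $V_{an}$ says that $h(v,v)$ lies in $\cO_F$ but not in $N(\varpi_E)\cO_F$ for primitive $v$. This is a congruence condition, so it persists for almost all $i$. We obtain $G_i$, $X_i$, $K_{r,i}$, $a_{\lambda,i}$, and $G$ and $X$ are smooth over $R$.

A sequence $g_i$ or $g_i\theta$ is bounded if the entries of $g_i^{\pm1}$ are. Choose $\psi_{F_i}$ and $\mu_{j,i}$ whose values on a bounded sequence in $F_i$, respectively $E_i^*$, are for almost all $i$ the values at the limit. The same then holds for $\omega_i$ and $\chi_i$, and the Gauss sums $\varepsilon(\frac12,\omega,\psi_F)$ agree.

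We use the following principle without further mention. To prove that, for almost all $i$, a property holds at every point of a uniformly bounded set, it suffices to prove it along every sequence of such points. Indeed one may choose a counterexample for each $i$ that has one.

In particular the limit identifies, for almost all $i$, the $K_{r,i}$-cosets and the $K_r$-cosets in balls of a given radius. So $f\in C_c^\infty(X)$ has \emph{lifts} $f_i$, unique for almost all $i$. They have uniformly bounded support, are bi-invariant under $K_{r,i}$ if $f$ is under $K_r$, and satisfy $f_i(x_i)=f(\lim x_i)$. For given $f,f'$ we have $(f*f')_i=f_i*f'_i$ for almost all $i$.

\subsection{Hecke algebras and Jacquet modules}\label{hecke}

\begin{st}{Proposition}
Fix $r$. For almost all $i$ there is an isomorphism $\kappa_i:\cH(G,K_r)\to\cH(G_i,K_{r,i})$, such that each $f$ satisfies $\kappa_if=f_i$ for almost all $i$. It preserves $f\mapsto f(1)$ and commutes with adjoints, with $\theta$ and with unramified twists. The resulting equivalences on representations of level $\le r$ commute with Jacquet functors and parabolic induction. They preserve cuspidal representations, discrete series and tempered representations.
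\end{st}

Put $h_g=e_r*\delta_g*e_r$. For $k,k'\in K$ and dominant $\lambda,\nu$ we have $h_{ka_\lambda k'}=h_kh_{a_\lambda}h_{k'}$ and $h_{a_\lambda}h_{a_\nu}=h_{a_{\lambda+\nu}}$. So the algebra is generated by the $h_k$ and finitely many $h_{a_\lambda}$. The lifts of these generators satisfy a finite set of defining relations for almost all $i$, and this defines $\kappa_i$.

It sends $h_{ka_\lambda k'}$ to $h_{k_ia_{\lambda,i}k_i'}$ for all dominant $\lambda$. Hence it is surjective, preserves the value at $1$, and commutes with unramified twists. Compatibility with adjoints and with $\theta$ is checked on generators. Since $\|f\|_2^2=(f^**f)(1)$, the map $\kappa_i$ is an isometry, so it is injective.

Let $MN$ be a standard parabolic subgroup. Call $m\in M$ positive if $m$ conjugates $K_r\cap N$ into itself and $m^{-1}$ does the same for $K_r\cap\bar N$. Choose $z=a_\lambda$ central in $M$ and strictly contracting on $N$. By Jacquet's lemma, $(\pi_N)^{K_r\cap M}$ is the localization of $\pi^{K_r}$ at $h_z$. For positive $m$, the element $h_m^M$ acts on it as $h_m$, up to a modulus factor. The Hecke algebra of $M$ is generated by $(h_z^M)^{-1}$ and finitely many such $h_m^M$. For almost all $i$ their lifts $m_i$ are positive, $\kappa_ih_m=h_{m_i}$ and $\kappa_ih^M_m=h^M_{m_i}$. So the Jacquet functors correspond, and so do their right adjoints. Casselman's criteria give the last assertion.

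\medskip
The set of admissible $i$ depends on $r$ and not on the representation. For $r\le r'$ the two isomorphisms agree on generators, hence on $\cH(G,K_r)$, for almost all $i$. We therefore omit $r$ from the notation. In the twisted case we put $\kappa_i(f\theta)=(\kappa_if)\theta$.

\subsection{Whittaker functionals and parameters}\label{whit}

\begin{st}{Lemma}
Let $G$ be $GL(n,E)$ or $U(n)$, and fix $r$. For almost all $i$ and all $\pi$ of level $\le r$, the spaces of Whittaker functionals of $\pi$ and $\kappa_i\pi$ are naturally isomorphic, compatibly with $\theta$.
\end{st}

Let $\cW$ be the right $\cH(G,K_r)$-module of $(N_0,\chi)$-coinvariants of $C_c^\infty(G/K_r)$. The Whittaker functionals of $\pi$ form the dual of $\cW\otimes_{\cH}\pi^{K_r}$, so it suffices to compare the modules $\cW$.

Let $w_g$ be the class of $\delta_g*e_r$. A basis of $\cW$ is given by the $w_{a_\lambda k}$, where $k$ runs over representatives of $(N_0\cap K)\backslash K/K_r$ and $\chi$ is trivial on $a_\lambda(N_0\cap K_r)a_\lambda^{-1}$. This condition can be tested in the rank one standard Levi subgroups, since the projection of $N_0$ to each of them preserves $K_r$. It amounts to one lower bound on $\lambda$ for each simple root. Thus it says that $\lambda-\lambda_0$ is dominant, for a $\lambda_0$ that also serves for almost all $i$.

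For dominant $\nu$ the Iwahori factorization gives $w_{a_{\lambda_0}}h_{a_\nu k}=w_{a_{\lambda_0+\nu}k}$. So $\cW$ is cyclic. The annihilator of the generator is finitely generated, and these finitely many relations lift for almost all $i$. We get a module map $\cW\to\cW_i$ that sends a basis to a basis. Compatibility with $\theta$ is checked on the generator. This proves the lemma.

\medskip
Deligne \cite{De} identifies $W_F$ and $W_{F_i}$ modulo ramification subgroups whose index in the upper numbering tends to infinity. This is compatible with $E$, $E_i$ and with class field theory. It gives a correspondence $\sigma\mapsto\sigma_i$ that respects sums, conjugate duals, signs and twists by the $\mu_j$. In particular $A(\ph)=A(\ph_i)$.

For $GL(n,E)$ our $\kappa_i$ is Kazhdan's isomorphism. By \cite[\S6]{ABPS} or \cite[\S7]{G1}, once $i$ is large in terms of $n$ and $r$, one has $\kappa_i\pi(\sigma)=\pi(\sigma_i)$ for all $\sigma$ of level $\le r$. With the lemma we obtain, for almost all $i$ and all $\sigma\simeq\sigma^*$ of level $\le r$,
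$$\kappa_i\tpi(\sigma)=\tpi(\sigma_i).\eqno(1)$$

\subsection{Orbital integrals}\label{orb}

\begin{st}{Lemma}
Let $P_i\in\cC_i$ tend to $P\in\cC$. The following hold for almost all $i$.

(i) $P_i$ is elliptic if and only if $P$ is. Every $x\in X$ above $P$ is the limit of a sequence $x_i$ above $P_i$, and this gives a bijection between the classes above $P$ and those above $P_i$.

(ii) For such $x_i$ and any given $f$, one has $J(x_i,f_i)=J(x,f)$. The transfer factors at $x_i$ and $x$ agree for corresponding factorizations.
\end{st}

The irreducible factors of $P$ lift uniquely by Hensel's lemma. The lifts are irreducible, because monic factors of $P_i$ are bounded and so have limits. Hence the factorization types, with the action of $*$, agree, and so do the numbers of classes. The map $x\mapsto P_x$ is smooth over $R$ on the regular set, as one sees after splitting $E$. So $x$ lifts.

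We claim that
$$\text{if }x_i'=g_i^{-1}x_ig_i\text{ is bounded, then }g_i\in T_{x_i}b_i\text{ with }b_i\text{ bounded.}\eqno(1)$$
Lifting cyclic vectors gives a bounded $b_i\in GL(n,E_i)$ with $b_i^{-1}y_ib_i=y_i'$. Then $g_i=t_ib_i$ with $t_i\in A_i$, which settles the linear case. In the other cases $t_it_i^*$ is bounded: it is the inverse of $b_i$ times its adjoint in the unitary case, and $b_ix_i'b_i^{-1}=(t_it_i^*)^{-1}x_i$ in the twisted case.

As $|\disc P_i|$ is bounded below, an element of $A_i$ is bounded as soon as its eigenvalues are. On a field factor of $A_i$ stable under $*$ we have $|t_i|^2=|t_it_i^*|$. On a pair of factors exchanged by $*$, multiply $t_i$ by an element of $T_{x_i}$ to make one coordinate $1$; the other is then a coordinate of $t_it_i^*$. This proves (1). It follows that elements with conjugate lifts are conjugate, which gives (i).

For $f$ bi-invariant under $K_r$,
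$$J(x,f)=|D(x)|^{1/2}\vol(K_r)\sum_{g\in T_x\backslash G/K_r}f(g^{-1}xg)\,[T_x^c:T_x\cap gK_rg^{-1}].$$
By (1), the double cosets that contribute over $F_i$ have bounded representatives. The centralizer is a torus over $R$, so its points lift. Hence the limit matches these double cosets with those that contribute over $F$. The groups $T^c_{x_i}$ are uniformly bounded with limit $T_x^c$, so the indices agree too.

Finally, lifting a cyclic vector gives $c_i$ tending to $c$. All the arguments of the characters in \ref{transfer}~(1) then converge to non-zero limits. This proves (ii).

\section{Finiteness}

\subsection{Elliptic elements of small discriminant}\label{tight}

The last lemma says nothing about sequences whose limit is not regular. The following estimate controls them.

\begin{st}{Proposition}
Let $X$ be of any of the three kinds and $f\in C_c^\infty(X)$. There are $C,\beta>0$ such that, for almost all $i$ and all $\eta>0$,
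$$\int_{P\ {\rm elliptic},\ |\fd(P)|\le\eta}|J^{st}(P,f_i)|^2\,dP\le C\eta^\beta .$$
\end{st}

We work over $F_i$ and omit the index. All constants are independent of $i$, $\eta$ and $\lambda$. We may take for $f$ the characteristic function of a ball $\Omega$ of fixed radius; it is stable under conjugation by $K$. There are at most $2^n$ classes above $P$. By Cauchy--Schwarz and \ref{groups}~(2), the integral is at most $2^n$ times the integral of $\int_{T_x\backslash G}1_\Omega(g^{-1}xg)\,dg$ over the elliptic $x\in\Omega$ with $|\fd(P_x)|\le\eta$.

Here $T_x$ has volume $1$, except in the linear case, where $T_x/\varpi_E^{\mathbb Z}$ has volume at least $1$. By the Cartan decomposition it suffices to bound
$$\sum_{\lambda\ {\rm dominant}}\delta_\lambda^{-1}\vol\{x\in\Omega_\lambda:\ x\text{ elliptic},\ |\fd(P_x)|\le\eta\},\qquad\Omega_\lambda=\Omega\cap a_\lambda\Omega a_\lambda^{-1}.\eqno(1)$$
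In the linear case the sum is restricted to $\lambda_n=0$. In the twisted case, comparing elementary divisors shows that $\Omega_\lambda$ is empty unless all $\lambda_j+\lambda_{n+1-j}$ are bounded; we keep only those $\lambda$. Put $|\lambda|=\lambda_1-\lambda_n$. The number of terms with a given $|\lambda|$ grows polynomially.

For a suitable constant $b$, the matrix of any $x\in\Omega_\lambda$ (meaning $g$ if $x=g\theta$) lies in the lattice
$$L_\lambda=\{u\in M_n(E):\ u_{jk}\in\varpi_E^{\max(0,\lambda_j-\lambda_k)-b}\cO_E\}.$$
We shall find $\beta_1,\beta_2>0$ such that
$$\vol\{x\in\Omega_\lambda:|\fd(P_x)|\le\eta\}\le C\delta_\lambda\eta^{\beta_1},\eqno(2)$$
$$|\fd(P_x)|\le Cq^{-\beta_2|\lambda|}\quad\text{for elliptic }x\in\Omega_\lambda.\eqno(3)$$
Granting these, each term of (1) is at most
$$C\min(\eta,q^{-\beta_2|\lambda|})^{\beta_1}\le C\eta^{\beta_1/2}q^{-\beta_1\beta_2|\lambda|/2},$$
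and the proposition follows.

\medskip
We prove (2). Let $Q\ne0$ be a polynomial over $F$ of degree $\le m$ in $N$ variables, and let $\|Q\|$ be the largest absolute value of a coefficient. The following bound is classical:
$$\vol\{u\in\cO_F^N:|Q(u)|\le\eta\|Q\|\}\le Nm\,\eta^{1/Nm}.\eqno(4)$$
For $N=1$ and $\eta<1$, such a $u$ lies within $\eta^{1/m}$ of a root. In general, expand in the last variable and pick a coefficient $Q_k$ with $\|Q_k\|=\|Q\|$. Use induction where $|Q_k|\le\eta^{(N-1)/N}\|Q\|$, and the case of one variable elsewhere.

In the linear and twisted cases, Haar measure on $\Omega$ is comparable to additive measure, and $\vol L_\lambda=\delta_\lambda\vol L_0$. Multiply $N_{E/F}\fd(P_x)$ by a power of the norm of the determinant to get a polynomial $Q$ on the $F$-space $M_n(E)$. All the $L_\lambda$ contain the same diagonal lattice. Over the limit field, that lattice contains a point where $Q\neq0$. Lifting this point shows that $\|Q\|$, computed in a basis of $L_\lambda$, is bounded below. So (4) gives (2).

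In the unitary case we linearize by a Cayley transform that is valid in characteristic $2$. Lift $n+1$ distinct elements $z$ of norm $1$ from the limit field. The polynomial $t\mapsto\det(1-tx)$ has constant term $1$. By Lagrange interpolation there is $b_0>0$ such that each $x$ satisfies $|\det(1-zx)|\ge b_0$ for one of these $z$. Fix $z$, restrict to the $x\in\Omega_\lambda$ satisfying this inequality, and put
$$Y=(\alpha-\bar\alpha zx)(1-zx)^{-1},\qquad\text{so that}\quad zx=(Y-\alpha)(Y-\bar\alpha)^{-1}.$$
Then $Y$ belongs to the space $\mathfrak h$ of self-adjoint endomorphisms. The matrix $Y-\bar\alpha=(\alpha-\bar\alpha)(1-zx)^{-1}$ is bounded together with its inverse. The map is equivariant, so $a_\lambda^{-1}Ya_\lambda$ is bounded as well. Thus $Y\in\mathfrak h\cap L_\lambda$, after increasing $b$.

Give $\mathfrak h\cap M_n(\cO_E)$ volume $1$. In the coordinate $Y$, Haar measure is $b_1|N_{E/F}\det(Y-\alpha)|^{-n}dY$. The constant $b_1$ is bounded, because a fixed small ball around $Y=0$ maps into one coset of $K_1$. The adjoint preserves the lower, diagonal and upper blocks defined by $M_0$. Hence $\vol(\mathfrak h\cap L_\lambda)=\delta_\lambda\vol(\mathfrak h\cap L_0)$, and the block diagonal part of $\mathfrak h\cap L_\lambda$ does not depend on $\lambda$. Multiplying $N_{E/F}\fd(P_x)$ by a power of $N_{E/F}\det(Y-\bar\alpha)$ gives a polynomial in $Y$. In the limit it is non-zero on the block diagonal part, since regular elements are dense in $M_0$. We conclude by (4) as before.

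\medskip
We prove (3), for which we may assume that $|\lambda|$ is large. Some gap $\lambda_k-\lambda_{k+1}$ is at least $|\lambda|/n$. Consider first the unitary and twisted cases. The gap at $n-k$ is then the same up to a constant, so we may take $k\le n/2$.

Put $\xi=Cq^{-|\lambda|/2n}$ with $C$ large. The matrix of $x$ is within $\xi$ of a block lower triangular matrix with blocks of sizes $k,n-2k,k$, and so is $y$. Let $Q_1,Q_2,Q_3$ be the characteristic polynomials of the diagonal blocks of $y$. Then
$$\|P_x-Q_1Q_2Q_3\|\le\xi,\qquad\|Q_3-Q_1^*\|\le\xi .$$
In the unitary case the second inequality holds because $x^{-1}$ is the adjoint of $x$. In the twisted case, if $g_1,g_3$ are the outer blocks of $g$, those of $y$ are close to $g_1\theta(g_3)$ and $g_3\theta(g_1)$, and it holds again.

As $x$ is elliptic, $P_x$ has integral coefficients, and hence so do the $Q_j$. If $|\disc P_x|\le\xi$ we are done. Otherwise
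$$|{\rm Res}(Q_1,Q_2Q_3)|^2\ge|\disc(Q_1Q_2Q_3)|=|\disc P_x|>\xi .$$
Hensel's lemma gives a monic factor $P'$ of $P_x$ with $\|P'-Q_1\|\le\xi^{1/2}$. Ellipticity forces $P'=P'^*$, so $\|Q_3-Q_1\|\le C\xi^{1/2}$. Then $P_x$ is within $C\xi^{1/2}$ of $Q_1^2Q_2$, whose discriminant is zero. Therefore $|\disc P_x|\le C\xi^{1/2}$.

In the linear case, multiply $x$ by a fixed power of $\varpi$ to make it integral, and use two blocks. If $|\disc P_x|>\xi$, the same argument factors $P_x$, contradicting ellipticity. This proves (3) and the proposition.

\subsection{The level of a packet}\label{level}

\begin{st}{Proposition}
For each $r$ there is $r'$ such that, for almost all $i$ and every pair $(\ph,\ep)$ over $F_i$, if one of $\pi(\ph)$ and $\tau(\ph,\ep)$ has level $\le r$, then both have level $\le r'$.
\end{st}

By part (iii) of the theorem over $F_i$, we may assume $\ph$ discrete. Take a sequence of discrete pairs $(\ph^i,\ep^i)$. Let $\pi^i$ be one of the two sequences $\tpi(\ph^i)$ and $\tau(\ph^i,\ep^i)$, and let $\pi'^i$ be the other. They live on spaces $X$ and $X'$, which we may suppose independent of $i$. Assuming that $\pi^i$ has level $\le r$, we must show that the level of $\pi'^i$ is bounded.

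There are finitely many discrete series, or $\theta$-discrete representations, of level $\le r$. So $\kappa_i^{-1}\pi^i$ is constant for almost all $i$. Take a pseudo-coefficient for one such index, truncate it at level $r$, and pull it back to a function $f$ on $X$. By \ref{hecke}, $f_i$ is a pseudo-coefficient of $\pi^i$ for almost all $i$.

Its transfer to $U(n)$ is killed by every $S_\ph$ other than $S_{\ph^i}$, which takes the value $\pm1$. By \ref{zero} (a) and (c),
$$\int_{ell}s_{\ph^i}(P)J^{st}(P,f_i)\,dP=\pm1 .$$
By Cauchy--Schwarz, \ref{zero}~(c) and \ref{tight}, we can fix $\eta$ so that the region $|\fd|\le\eta$ contributes at most $1/2$ in absolute value. Let $Z\subset\cC$ and $Z_i\subset\cC_i$ be the compact open sets of elliptic $P$ with $|\fd(P)|>\eta$. Then
$$\int_{Z_i}s_{\ph^i}(P)J^{st}(P,f_i)\,dP\ne0\quad\text{for almost all }i.\eqno(1)$$

Let $N(P)\ge1$ be the number of classes of $X'$ above $P\in Z$. Choose a ball $\Omega\subset X'$ that meets all classes above $Z$. Define $f'\in C_c^\infty(X')$ by
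$$f'(x)=\frac{J^{st}(P_x,f)}{N(P_x)\,J(x,1_\Omega)}\quad\text{if }x\in\Omega\text{ and }P_x\in Z,$$
and by $0$ elsewhere. Then $J(x,f')=1_Z(P_x)J^{st}(P_x,f)/N(P_x)$. Every sequence in $Z_i$ has its limit in $Z$. So by \ref{orb}, the same identity holds for $f'_i$ and $f_i$ at all regular points of $X'_i$, for almost all $i$.

If $X'=\tG_n$, the character identity over $F_i$ says that $\tr\pi'^i(f'_i)$ is the integral (1). Suppose $X'=U(V)$. The orbital integrals of $f'_i$ are supported on elliptic elements and constant on stable classes. For $n_1n_2\ne0$, the factor $\Delta$ is proportional on such a class to the product of a non-empty proper subset of the $k$ signs, so its sum over the class is zero. Thus $0$ is a transfer of $f'_i$ to these groups $H$. By Fourier inversion on $A(\ph^i)$, all members of the packet on $U(V)$ have the same trace on $f'_i$. Their sum is $e(V)$ times the integral (1).

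In both cases $\tr\pi'^i(f'_i)\ne0$. Since $f'$ is a fixed function, the $f'_i$ are bi-invariant under $K_{r',i}$ for a fixed $r'$. Hence $\pi'^i$ has level $\le r'$, as required.

\section{Stable packets}

\subsection{Construction}\label{construction}

\begin{st}{Proposition}
There is a bijection $(\ph,\ep)\mapsto\tau(\ph,\ep)$ from the pairs over $F$ onto the tempered representations of the groups $U(V^\pm)$ with the following property. For each $r$, for almost all $i$, and for all pairs with $\ph$ of level $\le r$,
$$\kappa_i\tau(\ph,\ep)=\tau(\ph_i,\ep).\eqno(1)$$
It satisfies (iii) and (iv) of \ref{main}, and \ref{zero}~(d).
\end{st}

Suppose first that all summands of $\ph$ are good. Write $\ph=\sigma\oplus\ph_0\oplus\sigma^*$ with $\ph_0$ discrete. By \ref{level}, $\tau(\ph_i,\ep)$ has bounded level. So $\kappa_i^{-1}\tau(\ph_i,\ep)$ is defined, and it is a constituent of $\pi(\sigma)\rtimes\tau_0$ for a discrete series $\tau_0$ of bounded level. It therefore lies in a finite set and is constant for almost all $i$. We define $\tau(\ph,\ep)$ to be that constant. There are finitely many such pairs of level $\le r$, so (1) holds for all of them at once.

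In general write $\ph=\sigma\oplus\ph_0\oplus\sigma^*$, where now $\ph_0$ is the sum of the good summands. Then $A(\ph)=A(\ph_0)$, and we put $\tau(\ph,\ep)=\pi(\sigma)\rtimes\tau(\ph_0,\ep)$. By \ref{hecke} and \ref{whit}, (1) holds for all $\sigma$ of level $\le r$ at once. In particular this representation is irreducible.

Injectivity follows from (1). If $\tau$ is tempered, \ref{level} bounds the level of the parameter of $\kappa_i\tau$, and (1) for a single suitable $i$ shows that $\tau$ is in the image. The last assertions are transported from $F_i$ by \ref{hecke} and \ref{whit}. This proves the proposition.

\medskip
We record a consequence of (1), \ref{whit}~(1) and \ref{level}.

\medskip
(2) {\slshape Given $r$, there is $r_1$ such that the following holds for almost all $i$ and all $K_r$-bi-invariant $f$. The traces of $f$, and of $\kappa_if$, vanish on the representations attached to parameters of level $>r_1$. For $\ph$ of level $\le r_1$, the traces of $f$ on $\tau(\ph,\ep)$ or $\tpi(\ph)$ equal those of $\kappa_if$ on $\tau(\ph_i,\ep)$ or $\tpi(\ph_i)$.}

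\subsection{Stability}\label{stability}

\begin{st}{Proposition}
On a product of linear groups and groups $U(m)$ over $F$, every $S_\ph$ is stable.
\end{st}

We argue by induction on the dimension of the group. Let $J^{st}(\cdot,f)=0$. If the group is a product $G'\times G''$, the kernel of $J^{st}\otimes J^{st}$ is spanned by the $f'\otimes f''$ with one factor in the kernel of $J^{st}$, and we are done by induction. So let the group be $U(n)$ or $GL(n,E)$.

Let $f_M$ be the constant term along a proper standard parabolic subgroup. By the descent formula, $J^{st}(\cdot,f_M)$ vanishes at the points that are regular in $G$, hence everywhere by local constancy. By induction and part (iii) of the theorem, $S_\ph(f)=0$ for all non-discrete $\ph$. By \ref{construction}~(2) the same holds for $f_i$, for almost all $i$. So $J^{st}(\cdot,f_i)$ has elliptic support, by \ref{zero}~(a).

Let $\ph$ be discrete and $\eta>0$. The supports of the $f_i$ are uniformly bounded. Hence by \ref{orb}, for almost all $i$, the function $J^{st}(\cdot,f_i)$ vanishes where $|\fd|>\eta$. By \ref{zero}~(c) and \ref{tight},
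$$|S_\ph(f)|=|S_{\ph_i}(f_i)|=\Bigl|\int_{ell,\ |\fd|\le\eta}s_{\ph_i}(P)J^{st}(P,f_i)\,dP\Bigr|\le C\eta^{\beta/2}.$$
Since $\eta$ is arbitrary, $S_\ph(f)=0$.

\section{Base change}

\subsection{Transfer and character identities}\label{identities}

\begin{st}{Proposition}
Fix $X$ and $H$ as in \ref{transfer}, and $r$.

(i) There is $r'$ such that every $K_r$-bi-invariant $f$ has a $K_{r'}$-bi-invariant transfer. If $X=\tG_n$ and $n_2=0$, every $K_r$-bi-invariant $f^H$ is the transfer of a $K_{r'}$-bi-invariant $f$.

(ii) For almost all $i$ and all $K_r$-bi-invariant $f$ and $f^H$, the following are equivalent:

(a) $f^H$ is a transfer of $f$;

(b) the identity \ref{main}~(1) holds for all $\ph_1,\ph_2$;

(c) $\kappa_if^H$ is a transfer of $\kappa_if$.
\end{st}

We may assume that $r$ is at least the level of the $\mu_j$. Over $F_i$, being a transfer is equivalent to the identities \ref{main}~(1), by the theorem and \ref{zero}~(a). So (b) and (c) are equivalent by \ref{construction}~(2). If (b) holds, then $f^H_i$ is a transfer of $f_i$ for almost all $i$. Lifting $(P_1,P_2)$ and applying \ref{orb} gives (a).

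We now prove (i), in the stronger form that the functions satisfy (b). Take $r_1\ge r$ as in \ref{construction}~(2). By \ref{level}, choose $r'\ge r_1$ such that, for almost all $i$, the packets of $H_i$ whose parameter has level $\le r_1$ consist of representations of level $\le r'$. Fix one such $i$ for which (b) and (c) are equivalent at level $r'$.

Let $f'$ be a transfer of $\kappa_if$. It is killed by $S_{\ph_1}\otimes S_{\ph_2}$ unless both parameters have level $\le r_1$. By \ref{zero}~(d), this condition on the parameter defines a union of Bernstein components of $H_i$. Project $f'$ to these components and truncate at level $r'$. No value $(S_{\ph_1}\otimes S_{\ph_2})(f')$ changes, so the result is still a transfer. Its inverse image under $\kappa_i$ satisfies (c), hence (b) and (a).

For the second assertion of (i), choose a function over $F_i$ with transfer $\kappa_if^H$, truncate it at level $r_1$, and pull it back in the same way.

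Finally assume (a). We have just found a transfer of $f$ that satisfies (b). Its difference with $f^H$ has zero stable orbital integrals, so $f^H$ satisfies (b) by \ref{stability}. This proves the proposition.

\medskip
All of the theorem of \ref{main} is now proved except uniqueness. Every function on $U(n)$ is a transfer from $\tG_n$, so the twisted identity determines $S_\ph$. Every element of $A(\ph)$ has the form $z_{\mu_2\ph_2}$, and every function on $U(V)$ has transfers. So the ordinary identities determine each $\tr\tau(\ph,\ep)$ by Fourier inversion. In particular the bijection depends neither on the $F_i$ nor on the ultrafilter.

\subsection{Reciprocal base change}

\begin{st}{Theorem}
Let $\pi$ be a $\theta$-discrete representation of $GL(n,E)$. There is exactly one $(n_1,n_2)$ for which $\tr\tpi$ is the transfer of a stable distribution on $U(n_1)\times U(n_2)$. The integer $n_1$ is the total dimension of the good summands of the parameter of $\pi$. The distribution may be taken to be the sum of the characters in a packet of discrete series.
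\end{st}

Each irreducible summand of the parameter has exactly one sign. So the parameter can be written in exactly one way as $\mu_1\ph_1\oplus\mu_2\ph_2$, and $\ph_1,\ph_2$ are discrete. Existence follows from \ref{main}~(1).

Transport a truncated pseudo-coefficient of $\kappa_i\tpi$ to a pseudo-coefficient $f$ of $\tpi$. For any other $(n_1,n_2)$, the functions $f$ and $0$ satisfy (b) of \ref{identities}, so $0$ is a transfer of $f$. Since $\tr\tpi(f)=1$, uniqueness follows.

\section{Classification of cuspidal representations}

\subsection{Discrete series and Jordan blocks}

Let $\ph$ be discrete, of length $\ell(\ph)$. By \ref{main}, its packet on each of $U(V^\pm)$ has $2^{\ell(\ph)-1}$ elements, and these packets partition the discrete series. By part (iii), for good $\sigma$ the representation $\pi(\sigma)\rtimes\tau(\ph,\ep)$ is irreducible if and only if $\sigma\subset\ph$. Thus packets are characterized by their Jordan blocks, as in \cite{M}.

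Write the summands as $\rho\otimes[a]$, where $\rho$ is a representation of $W_E$ and $[a]$ is the irreducible representation of $SL(2,{\mathbb C})$ of dimension $a$. We say that $\ph$ is \emph{without gaps} if $\rho\otimes[a]\subset\ph$ with $a>2$ implies $\rho\otimes[a-2]\subset\ph$. A character $\ep$ is then \emph{alternating} if it is $-1$ on $z_{\rho\otimes[a]}z_{\rho\otimes[a-2]}$ for each summand with $a\ge2$, where $z_{\rho\otimes[0]}=1$.

\begin{st}{Theorem}
The representation $\tau(\ph,\ep)$ is cuspidal if and only if $\ph$ is discrete and without gaps and $\ep$ is alternating.
\end{st}

In characteristic zero this is M{\oe}glin's theorem (\cite[\S8]{M}; see \cite{MR} for both hermitian spaces and Arthur's labelling). The conditions on $(\ph,\ep)$ and $(\ph_i,\ep)$ are the same, and $\kappa_i$ preserves cuspidality. We conclude by \ref{construction}~(1).

\subsection{Links with the parameters of Genestier--Lafforgue}

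Genestier and Lafforgue \cite{GeL} attach a semisimple parameter to each irreducible representation $\tau$, compatibly with parabolic induction and with V.~Lafforgue's global parameters. For $U(n)$, it is determined by its restriction $\ph^{GL}_\tau$ to $W_E$ \cite[8.1]{GGP}. We identify $\bar{\mathbb Q}_\ell$ with ${\mathbb C}$ and put $\ph^{ss}(w)=\ph(w,{\rm diag}(|w|^{1/2},|w|^{-1/2}))$.

\begin{st}{Proposition}
For $\tau=\tau(\ph,\ep)$ on $U(n)$ one has $\ph^{GL}_\tau\simeq\ph^{ss}$. In particular the parametrization of Genestier--Lafforgue for $U(n)$ has finite fibres.
\end{st}

By \ref{zero}~(d), which holds over $F$, we may assume $\tau$ cuspidal. Let $\rho$ be an irreducible bounded representation of $W_E$, and let $\mu(s)$ be Harish-Chandra's function for $\pi(\rho)|\,|_E^s\rtimes\tau$. Gan and Lomel\'{\i} \cite[Theorem 6.1]{GaL} express it through the global parameter of a globalization. By local-global compatibility, their result says that $\mu(s)$ has the same divisor as
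$$\gamma(s,\rho\otimes\phi^\vee)\,\gamma(-s,\rho^\vee\otimes\phi)\,\gamma(2s,{\rm As}\,\rho)\,\gamma(-2s,{\rm As}\,\rho^\vee)\eqno(1)$$
with $\phi=\ph_\tau^{GL}$. Here ${\rm As}$ is the Asai representation of sign $(-1)^n$. Over $F_i$ the same formula holds with $\phi=\ph_i$ \cite[3.3.1]{Mok}.

The map $\kappa_i$ preserves $f(1)$, traces, induction and unramified twists. It therefore preserves the Plancherel measure, whose density on the unitary axis is a constant times $\mu$ \cite{W1}. So the functions $\mu$ over $F$ and $F_i$ are proportional. Deligne's correspondence preserves $L$-factors. Hence (1) has the same divisor for $\phi=\ph^{GL}_\tau$ and for $\phi=\ph^{ss}$.

Let $m(s)$ be the multiplicity of $\rho|\,|_E^s$ in $\phi$. The product of the first two factors of (1) has order $2m(s)-m(s-1)-m(s+1)$ at $s$. This determines $m$, which has finite support on each set $s+{\mathbb Z}$. As $\rho$ is arbitrary, the two parameters agree. Finiteness of the fibres follows with the Langlands classification.

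\subsection{Links with Arthur packets}

Let $\psi$ be an $n$-dimensional representation of $W_E\times SL(2,{\mathbb C})\times SL(2,{\mathbb C})$, bounded on $W_E$ and conjugate self-dual of sign $(-1)^{n-1}$. Define $A(\psi)$ and $z_\psi$ as before. Let $s_\psi\in A(\psi)$ be the image of $-1$ in the second $SL(2,{\mathbb C})$, and let $\tpi(\psi)$ be attached to the associated Langlands parameter.

\begin{st}{Theorem}
There are unique unitary representations $\tau(\psi,\ep)$ of $U(n)$, of finite length and possibly zero, indexed by the characters of $A(\psi)$ trivial on $z_\psi$, with the following properties. The distribution $S_\psi=\sum\ep(s_\psi)\tr\tau(\psi,\ep)$ is stable and its transfer to $\tG_n$ is $\tr\tpi(\psi)$. If $\psi=\mu_1\psi_1\oplus\mu_2\psi_2$ and $f^H$ is a transfer of $f\in C_c^\infty(U(n))$, then
$$(S_{\psi_1}\otimes S_{\psi_2})(f^H)=\sum_\ep\ep(s_\psi z_{\mu_2\psi_2})\tr\tau(\psi,\ep)(f).\eqno(1)$$
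\end{st}

Over $F_i$ this is \cite[2.5.1, 3.2.1]{Mok}. We first bound the level of $\tau(\psi_i,\ep)$. Let $r$ bound the levels of $\pi(\psi)$ and of the $\mu_j$. Over $F_i$, let $f$ have zero projection to the Bernstein components whose parameters have level $\le r$. Then $f^H$ is killed by the tempered stable characters of level $\le r$. It is the transfer of a function on $\tG_{n_1}\times\tG_{n_2}$, and by \ref{zero}~(a) we may remove from that function its component of level $\le r$. So the left side of (1) is zero. By Fourier inversion, $\tau(\psi_i,\ep)$ lies in the components with parameters of level $\le r$. By \ref{level} its level is at most some fixed $r_1$.

Now let $f$ be a $K_{r_1}$-bi-invariant function over $F$. By \ref{identities}~(i) it has a transfer $f^H$, which is the transfer of some $\tilde f$ on $\tG_{n_1}\times\tG_{n_2}$, with levels depending only on $r_1$. By \ref{identities}~(ii) and \ref{whit}~(1), for almost all $i$ and all such $f$,
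$$\sum_\ep\ep(s_\psi z_{\mu_2\psi_2})\tr\bigl(\kappa_i^{-1}\tau(\psi_i,\ep)\bigr)(f)=\tr\bigl(\tpi(\psi_1)\otimes\tpi(\psi_2)\bigr)(\tilde f).$$
The right side does not depend on $i$. Hence neither does the semisimple representation $\kappa_i^{-1}\tau(\psi_i,\ep)$, and we call it $\tau(\psi,\ep)$. Stability and the identities for arbitrary functions follow from the implication (a)$\Rightarrow$(c) of \ref{identities}. Uniqueness follows as in the tempered case.

If $\tau$ is an irreducible constituent, then $\tr\tau(f*f^*)=\tr(\kappa_i\tau)(f_i*f_i^*)\ge0$ for every $f$. Its character is thus of positive type, so $\tau$ is unitary. This proves the theorem.

\end{document}
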